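\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\BZ}{\mathbb Z}\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}\newcommand{\BG}{\mathbb G}\newcommand{\FO}{\mathcal O}
\newcommand{\FD}{\mathcal D}
\newcommand{\pBPS}{p\mathrm{BPS}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spl}{Spl}\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{subsection}

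\begin{document}

\title[$p$-adic BPS invariants in every rank]{$p$-adic BPS invariants of K3 surfaces in every rank and with arbitrary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Moduli of sheaves, K3 surfaces, BPS invariants, $p$-adic integration}

\begin{abstract}
Carocci, Orecchia and Wyss proved that the $p$-adic BPS invariants of one-dimensional sheaves on a K3 surface with good reduction do not depend on the Euler characteristic. We extend these invariants, and their theorem, to sheaves of any rank on any K3 surface over any $p$-adic field.

We also compute them. In rank at most one, and in every rank if the surface has a genus one fibration, the invariant depends only on the square of the Mukai vector. It is a coefficient of an explicit product of zeta functions attached to a normal crossings model. No condition is imposed on $p$, on the reduction, on the polarization or on the divisibility of the Mukai vector.
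\end{abstract}
\maketitle

\section{Introduction}

BPS invariants are counts of sheaves on a Calabi--Yau threefold which remain integral in the presence of strictly semistable objects. For one-dimensional sheaves their basic symmetry is independence of the Euler characteristic $\chi$. On a local K3 surface this is part of a larger symmetry: the invariant of a Mukai vector $v$, whatever its rank and divisibility, depends only on $v^2$. Numerically this is Toda's multiple cover formula, proved by Maulik and Thomas \cite{MT}.

Carocci, Orecchia and Wyss \cite{COW} introduced a non-archimedean version of BPS invariants and proved its $\chi$-independence. On a K3 surface their integrals make sense even if there is no smooth model. This paper studies the larger symmetry in that generality.

\subsection{$\chi$-independence for smooth models}
Let $F$ be a finite extension of $\BQ_p$, with ring of integers $\FO$, uniformizer $\varpi$, residue field $k=\mathbb F_q$ and absolute Galois group $\Gamma$.

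In \cite{COW} the surface is smooth and projective over $\FO$. It is either del Pezzo, or K3 and subject to a normality and a codimension assumption. The sheaves are supported on curves of genus $g$ in an ample, base point free class $\beta$. One integrates the $g$-th power of the Hasse invariant of the obstruction gerbe. The main theorem \cite[Theorem 5.0.2]{COW} states that the integral over the preimage of each residue ball of $|\beta|$ is independent of $\chi$.

Groechenig, Wyss and Ziegler have since identified such integrals with Frobenius traces on BPS sheaves, first for del Pezzo surfaces \cite{GWZ24}, then for K3 surfaces in large residue characteristic \cite{GWZ26}. Over $\BC$, cohomological $\chi$-independence is due to Maulik and Shen \cite{MS} in the del Pezzo case. For symplectic surfaces it has been proved with Hecke operators \cite{DHKSV}. All these results concern complex surfaces or smooth models.

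\subsection{The invariants in every rank and their value}
Let $S$ be any K3 surface over $F$, and fix a non-zero $2$-form $\eta$ on it. Let $N=\BZ\oplus\mathrm{NS}(S_{\bar F})\oplus\BZ$ be the Mukai lattice. For $v\in N^\Gamma$ and a polarization $H$ on $S$, let $M_H(v)$ be the moduli space of geometrically Gieseker stable sheaves of class $v$. It is smooth of dimension $2n=v^2+2$, and in general not proper.

The Mukai form $\eta_v$ gives a measure $\mu=|\eta_v^n/n!|$ on $M_H(v)(F)$. The obstruction $\alpha$ to a universal sheaf gives a function $\varphi(x)=\exp(2\pi i\inv_F\alpha(x))$. We put
\begin{equation}\label{eq:def}
\pBPS(v)=\int_{M_H(v)(F)}\varphi^n\,d\mu .
\end{equation}
Suppose that we are in the K3 setting of \cite{COW} and that $\eta$ generates the canonical bundle of the model. Then $n=g$, and Serre duality over $\FO$ shows that $\eta_v^n/n!$ is a gauge form. So $\mu$ is their canonical measure, and \eqref{eq:def} is the sum of their $\pBPS$-function up to a normalizing power of $q$.

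By \cite{CP}, $S$ has a regular proper model $\mathcal X/\FO$ whose special fibre $\sum m_iD_i$ has simple normal crossings support. Let $\sum(a_i-1)D_i$ be the divisor of $\eta$ as a rational section of $\omega_{\mathcal X/\FO}$. For a non-empty set $I$ of indices, let $D_I^\circ$ be the locus of points lying on $D_i$ exactly for $i\in I$. Write $\zeta(Y,t)$ for the zeta function of a $k$-variety $Y$, and define $z_n(S)$ by
\begin{equation}\label{eq:product}
\sum_{n\ge0}z_n(S)\,t^n=\prod_{I}\ \prod_{\nu\in\BZ_{>0}^I}\zeta\bigl(D_I^\circ\times\BG_m^{|I|-1},\ q^{-1-a\cdot\nu}\,t^{m\cdot\nu}\bigr).
\end{equation}

We call $S$ \emph{elliptic} if $\Pic(S)$ contains a non-zero class of square zero. This holds if $S$ has a genus one fibration, with or without a section. By Meyer's theorem it holds whenever $\Pic(S)$ has rank at least $5$.

\begin{theorem}\label{main}
Let $S$ be a K3 surface over $F$, and let $M_H(v)$ be non-empty of dimension $2n>0$.
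\begin{enumerate}
\item The integral $\pBPS(v)$ converges absolutely and is the same for all $H$ with $M_H(v)\neq\emptyset$.
\item Let $e\in N^\Gamma$ be non-zero and isotropic. Among such classes $v$ orthogonal to $e$, the value $\pBPS(v)$ depends only on $v^2$. In particular $\pBPS(v+\chi e)$ is independent of $\chi$.
\item If $v$ has rank at most one, or if $S$ is elliptic and $v$ is arbitrary, then
\[\pBPS(v)=z_n(S).\]
\item Let $v=(0,\beta,\chi)$, where $\beta\in\Pic(S)$ and the general member of $|\beta|$ is smooth and geometrically connected. Then the push-forward of $\varphi^n\mu$ to $|\beta|(F)$ is independent of $\chi$.
\end{enumerate}
\end{theorem}

\subsection{Earlier work, consequences and what remains}
Evaluating (4) on residue balls gives the $\chi$-independence theorem of \cite{COW} for K3 surfaces, without its extra assumption. The main new content is in (1)--(3).

For a smooth model, \eqref{eq:product} is G\"ottsche's product \cite{Go}, and (3) reads $\pBPS(v)=q^{-2n}\#S_k^{[n]}(k)$. When the moduli space is smooth and projective over $\FO$, this follows from Frei's theorem \cite{Fr}. Here it also covers singular moduli spaces, for every $p$. For bad reduction the multiplicities $m_i$ may be divisible by $p$, and so may the order of $\alpha$. The theorem also produces rational points.

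\begin{corollary}\label{cor}
In the situation of Theorem \ref{main}(3), if $S$ has an effective zero-cycle of degree $n$, then $M_H(v)(F)\neq\emptyset$. The converse holds if $M_H(v)$ carries a universal sheaf.
\end{corollary}

Over $\BC$ one compares different Mukai vectors by deforming the surface. We keep $S$ fixed and use two operations defined over $F$. The first is wall-crossing towards an isotropic class. It follows Bayer and Macr\`i \cite{BM1,BM2}, with Ext-quivers used as by Arbarello and Sacc\`a \cite{AS}. The second is integration along Jacobians, which comes from \cite{GWZ20,COW}. We need it for twisted line bundles, and combine it with Beauville's birational map to the Hilbert scheme \cite{Be}. The exponent $n$ in \eqref{eq:def} is what makes the integrand compatible with both operations. A similar multiple of a Brauer class appears in Zhang's work on twisted derived categories \cite{Zh}.

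Formula \eqref{eq:product} is obtained by the method of Serre's mass formula \cite{Se}, and has the shape of Denef's formula for Igusa zeta functions. Mass formulas were related to Hilbert schemes by Wood and Yasuda \cite{WY}. Motivic integrals of Hilbert schemes of degenerating surfaces were studied in the tame setting by Pagano \cite{Pa}.

One would like (3) to hold for every $S$ and every $v$. We do not prove this when $v$ has rank at least two and $S$ is not elliptic. Our method needs an isotropic class $e$ with $|(v,e)|\le1$, and it then reduces the problem to the surface of objects of class $e$ (Proposition \ref{key}). In small Picard rank such a class need not exist.

\section{Moduli spaces of sheaves and complexes}

We fix an isomorphism $\bar F\cong\BC$ and write $\bar S=S_{\bar F}$. A \emph{root} is a class of square $-2$.

\subsection{The Mukai form}
Let $\Spl$ be the algebraic space over $F$ of simple objects of $D^b(S)$ without negative self-extensions. It is smooth, of dimension $2n(E)=v(E)^2+2$ at $E$ \cite{In}. The universal object lives on a $\BG_m$-gerbe $\alpha$ over $\Spl$. We call $E$ \emph{rigid} if $n(E)=0$.

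Let $\mathcal E$ be a perfect complex on $S\times U$, with $U$ smooth. The correspondence $\mathrm{ch}_2(\mathcal E)$ takes $\eta$ to a $2$-form on $U$. This form commutes with base change, is additive in exact triangles, vanishes for constant families, and equals $\eta$ for the family of points of $S$. Up to sign it is the Serre duality pairing on Kodaira--Spencer classes, so it defines a symplectic form on $\Spl$, the Mukai form \cite[\S10.3--10.4]{HL}, \cite{In}. Since cycles extend to compactifications, the Mukai form is regular on any smooth projective model of a component of $\Spl$. In particular all the volumes below are finite.

\begin{lemma}\label{additive}
Let $U\to\Spl$ be \'etale, with $U$ connected. Suppose that the corresponding family $E$ is an iterated extension of families $E_1,\dots,E_l$ of objects of $\Spl$, with repetitions allowed. Then $(E_1,\dots,E_l)\colon U\to\Spl^l$ has injective differential. In particular $n(E)\le\sum n(E_i)$.
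\end{lemma}
\begin{proof}
By additivity the symplectic form of $U$ is pulled back from $\Spl^l$.
\end{proof}

\subsection{Galois invariant stability conditions}
Let $\Stab$ be Bridgeland's distinguished component of stability conditions on $\bar S$. Write central charges as $Z=(\Omega,-)$ with $\Omega\in N_\BC$. Among the $\Omega$ whose real and imaginary parts span a positive plane, let $\mathcal P^+$ be the component containing $\exp(iH)$. Let $\mathcal P_0^+$ be the complement in $\mathcal P^+$ of the hyperplanes orthogonal to roots. Then $\Stab\to\mathcal P_0^+$ is a covering \cite[Theorem 1.1]{Br}, and it is $\Gamma$-equivariant.

Let $\FD$ be the connected component of $\Stab^\Gamma$ containing the geometric conditions with $\Omega=\exp(\xi+i\omega)$, where $\xi,\omega\in\Pic(S)_\BR$, $\omega$ is ample and $\omega^2>2$.

\begin{lemma}\label{reach}
No root of $N$ is orthogonal to $N^\Gamma$, and $\FD$ surjects onto $\mathcal P_0^+\cap N^\Gamma_\BC$.
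\end{lemma}
\begin{proof}
Such a root would be $(0,c,0)$ with $c^2=-2$ and $c\cdot H=0$, contrary to Riemann--Roch. Hence $\mathcal P_0^+\cap N^\Gamma_\BC$ is the complement of a locally finite union of complex hyperplanes in a connected complex manifold. So it is connected. By uniqueness of lifts, a path in it lifts to a path of invariant stability conditions.
\end{proof}

Call $v$ \emph{admissible} if $v^2>0$, or if $v^2=0$ and $v$ is primitive. We use the following facts from \cite{Br,To} and \cite[\S2]{BM2}. The walls for $v$ are locally finite, and $\sigma$ is \emph{generic} if it lies on none. The $\sigma$-stable objects of class $v$ and fixed phase form an open subspace $M_\sigma(v)\subset\Spl_{\bar F}$ of finite type. For $\sigma$ generic and $v^2\geq0$, it is non-empty exactly when $v$ is admissible. Every $M_H(v)$ is $M_\sigma(v)$ for some $\sigma\in\FD$ near the large volume limit.

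The semistable objects have a good moduli space $\overline M_\sigma(v)$, whose points are the polystable objects \cite[Theorem 21.24]{BL}. Both spaces are defined over $F$ when $v$ and $\sigma$ are invariant.

\subsection{Crossing a wall}
The space $\FD$ may be contained in a wall, and stable objects may disappear on a wall. We therefore need a substitute for $M_\sigma(v)$ which exists for all $\sigma$.

\begin{proposition}\label{wall}
Let $v$ be admissible, with $v^2=2n-2$. Let $\sigma\in\Stab$, and let $\sigma'$ be generic and sufficiently close to $\sigma$. Consider the semisimplification map $\gr\colon M_{\sigma'}(v)\to\overline M_\sigma(v)$.
\begin{enumerate}
\item The closure $X_\sigma(v)$ of its image does not depend on $\sigma'$.
\item $M_{\sigma'}(v)$ is irreducible and maps birationally to $X_\sigma(v)$.
\item At a general point of $X_\sigma(v)$ the non-rigid stable summands $E_1,\dots,E_l$ have multiplicity one and $\sum n(E_i)=n$. The tuples $(E_1,\dots,E_l)$ fill an open subset of $\Spl^l$.
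\end{enumerate}
\end{proposition}

\begin{proof}
Let $x=\bigoplus E_i^{\oplus d_i}$ be polystable. By formality \cite{Da}, the extension closure of the $E_i$ is the category of nilpotent modules over the preprojective algebra of a quiver $Q$. The double of $Q$ has $\dim\Ext^1(E_i,E_j)$ arrows from $i$ to $j$. Thus $Q$ has $n(E_i)$ loops at $i$, and it depends only on the classes $v(E_i)$. The fibre $\gr^{-1}(x)$ is in bijection with the isomorphism classes of $\theta$-stable nilpotent modules of dimension $\mathbf d=(d_i)$, where $\theta_i=-\mathrm{Im}\bigl(Z'(E_i)/Z'(v)\bigr)$.

(1) Two choices of $\sigma'$ can be joined, near $\sigma$, by a path meeting the walls at general points. So we may assume that $\sigma$ is general on a wall, and compare its two sides. All $v(E_i)$ then lie in a lattice of rank two containing $v$. The two sides therefore give parameters $\theta$ and $-\theta$, up to positive scalars. Passing to the dual module exchanges $\theta$-stability with $(-\theta)$-stability, and it preserves nilpotency and $\mathbf d$. Hence the two images agree.

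(2) Over a dominant \'etale cover of any component of $M_{\sigma'}(v)$, the Jordan--H\"older filtration for $\sigma$ exists in the family. Lemma \ref{additive} shows that $\gr$ is generically finite on this component, and that $n\le\sum n(E_i)$ at a general point $x$ of its image. Whether a polystable object lies in the image depends only on $(Q,\mathbf d,\theta)$. So the $E_i$ can be deformed independently without leaving the image. This gives
\begin{equation}\label{eq:sum}
\textstyle\sum_i n(E_i)=n,
\end{equation}
as well as the last assertion of (3).

The quiver variety $\mathfrak M_\theta(\mathbf d)$ is irreducible \cite[Theorem 1.2]{BS}. It is projective and $\BG_m$-equivariant over the cone $\mathfrak M_0(\mathbf d)$, so its fibre over the vertex is connected. For general $x$, the stable nilpotent modules form a finite, non-empty, open subset of that fibre. Hence there is only one. Thus $\gr$ is birational onto $X_\sigma(v)$.

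With (1), this shows that the spaces $M_{\sigma'}(v)$ of all chambers are birational. After applying standard autoequivalences, one of them is a moduli space of stable sheaves of positive rank for a general polarization. That space is irreducible \cite[\S4]{KLS}.

(3) As a $\theta$-stable module exists, $\mathbf d$ is a positive root of $Q$ \cite[Theorem 1.3]{BS}. The Euler form of $Q$ gives $1-\langle\mathbf d,\mathbf d\rangle=n\geq1$, so $\mathbf d$ is imaginary. Reflections at loop-free vertices take it to a vector $\mathbf d'$ in the fundamental region, with $d_i'=d_i$ whenever $n(E_i)>0$. By Kac's theorem \cite{KR} there are two cases.

In the first, the general representation of $Q$ of dimension $\mathbf d'$ is indecomposable, and it depends on at most $n$ parameters. The characteristic polynomials of the loops supply $\sum n(E_i)d_i$ independent parameters. By \eqref{eq:sum}, $d_i=1$ whenever $n(E_i)>0$.

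In the second, the support of $\mathbf d'$ is tame and $n=1$. The support contains a loop, so it is a single vertex $i$ with one loop. Then $d_i$ divides $\mathbf d$, hence divides the primitive vector $v$. So again $d_i=1$.
\end{proof}

\subsection{Isotropic classes and twisted sheaves}\label{sec:iso}
Let $e$ be primitive and isotropic, and let $\sigma'$ be generic for $e$. Then $T=M_{\sigma'}(e)$ is a K3 surface. A \emph{twisted sheaf} on $T$ is a sheaf on the gerbe $\alpha$ whose weight is opposite to that of the universal object. The universal object induces an equivalence $\Psi$ from the derived category of twisted sheaves to $D^b(\bar S)$, which identifies $\mathrm{NS}(T)$ with $e^\perp/e$ \cite[\S7]{BM1}. All points of $T$ are stable of one phase, so $\sigma'$ corresponds to a geometric stability condition on $T$ \cite[\S10--11]{Br}, \cite[\S3.1]{HMS}.

If $e\in N^\Gamma$ and $\sigma'$ is close to $\sigma\in\FD$, then the open subset $T^\circ=M_\sigma(e)$ of $T$ is defined over $F$. So is the restriction of $\Psi$ to twisted sheaves with proper support in $T^\circ$.

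\begin{proposition}\label{cusp}
Let $e\in N^\Gamma$ be primitive and isotropic, and let $v\in N^\Gamma$ be admissible, with $v^2=2n-2$. In each of the following cases there are $\sigma\in\FD$ and a nearby $\sigma'$, generic for $e$ and $v$, with the stated properties.
\begin{enumerate}
\item[(a)] Suppose $(v,e)=\pm1$. Then $T^\circ=T$. Up to shift, the general object of $M_{\sigma'}(v)$ is $\Psi(L\otimes I_W)$, where $L$ is a fixed twisted line bundle and $W\subset T$ has length $n$.
\item[(b)] Suppose $(v,e)=0$, and let $\beta$ be the image of $v$ in $e^\perp/e$. If $v^2=0$, suppose that $\beta$ is primitive. If $v^2>0$, suppose that no isotropic class of $e^\perp/e$ has product $1$ with $\beta$. Then, up to shift, the general object of $M_{\sigma'}(v)$ is $\Psi(L)$, where $L$ is a twisted line bundle on a smooth connected proper curve of genus $n$ contained in $T^\circ$.
\end{enumerate}
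\end{proposition}

\begin{proof}
Choose an isotropic $e^*\in N^\Gamma_\BQ$ with $(e,e^*)=-1$. Let $\Lambda\cong(e^\perp/e)_\BQ$ be the orthogonal complement of $e$ and $e^*$. Write $(r,c,s)$ for $re^*+c+se$ with $c\in\Lambda$; on $N$ the coordinate $r$ is an integer. The vector $\exp(\xi+i\omega)$ lies in $\mathcal P^+$ for $\omega$ in one half of the positive cone of $\Lambda_\BR$. Changing the sign of $v$, we assume that $r(v)=1$ in case (a), and that $\beta$ lies in the closure of this half in case (b).

\emph{Choice of $\sigma$.} Take $\xi,\omega_0\in\Lambda^\Gamma_\BR$ very general, with $\omega_0$ in this half, and put $\Omega=\exp(\xi+it\omega_0)$. In case (a) we require $(c(v)-\xi)\cdot\omega_0>0$. In case (b) we require $\delta\cdot\omega_0<0$ for each root $\delta$ of $e^\perp/e$ with $\delta\cdot\beta<0$. This can be arranged by moving $\omega_0$ towards $\beta$, since the segment joining them crosses only finitely many root hyperplanes.

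Let $u\in N$ satisfy $u^2\ge-2$. Assume that $Z(u)=0$ or, in case (b), that $Z(u)\in[0,1]\cdot Z(v)$. We claim that
\begin{equation}\label{eq:large}
(u,e)=0\quad\text{if $t$ is large,}
\end{equation}
uniformly in $u$ and in a neighbourhood of $(\xi,\omega_0)$ in $\Lambda_\BR^2$. Indeed, if $\exp(-\xi)u=(r,c,s)$, then
\[Z(u)=\tfrac12rt^2\omega_0^2-s+it\,\omega_0\cdot c .\]
So $\omega_0\cdot c$ and $s-\frac12rt^2\omega_0^2$ are bounded. By the Hodge index theorem $c^2$ is bounded above. Therefore $u^2=c^2-2rs\le C(1+|r|)-r^2t^2\omega_0^2$ for a constant $C$, which forces $r=0$.

A root in $e^\perp$ with $Z=0$ would be orthogonal to $N^\Gamma$, because $\omega_0$ is very general. Thus Lemma \ref{reach} lifts $\Omega$ to some $\sigma\in\FD$ when $t$ is large. Let $\sigma'$ be obtained by a very general small perturbation $(\xi',\omega_0')$ in $\Lambda_\BR^2$. Since $\sigma'$ is geometric on $T$, the class $\omega_0'$ is ample on $T$.

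\emph{The complement of $T^\circ$.} Let $u$ be the class of a stable factor of a strictly $\sigma$-semistable object of class $e$. Then $Z(u)$ is real. As $(\xi,\omega_0)$ is very general, the projection of $u$ to $N^\Gamma_\BQ$ is $\lambda e$ with $0<\lambda<1$.

In case (a) this contradicts $(u,v)\in\BZ$. So $T^\circ=T$, and $\sigma$ is itself geometric on $T$. We may increase $t$ further within $\FD$. In the large volume limit the stable objects of class $v$ are the torsion-free twisted sheaves of rank one and of that class. This proves (a).

In case (b), $u$ has non-zero image in the negative definite orthogonal complement of $\Lambda^\Gamma$ in $\Lambda$. So all the factors are rigid. Hence $T\setminus T^\circ$ consists of finitely many S-equivalence classes, and it is not all of $T$ by Lemma \ref{additive}. By the positivity lemma \cite[Lemma 3.3]{BM1}, a curve $D$ of S-equivalent objects satisfies $\omega_0\cdot D=0$. As $\omega_0$ is very general in $\Lambda^\Gamma_\BR$, this implies $\beta\cdot D=0$.

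\emph{End of case (b).} By the choice of $\omega_0$, the class $\beta$ is nef on $T$. By our hypothesis and Saint-Donat's theorem \cite{SD}, $|\beta|$ is base point free of dimension $n$, and its general member is smooth and connected of genus $n$. That member avoids $T\setminus T^\circ$ by the previous paragraph. By Tsen's theorem it carries twisted line bundles, and their classes are all the lifts of $\beta$ to $e^\perp$.

Such line bundles are stable in the large volume limit along $t\mapsto\exp(\xi'+it\omega_0')$. This ray crosses no wall for $v$ beyond $\sigma'$. Indeed, by \eqref{eq:large} such a wall would be defined by classes in $e^\perp$, and whether these are aligned with $v$ does not depend on $t$. So the line bundles of class $v$ form a $2n$-dimensional family in $M_{\sigma'}(v)$. It is dense by Proposition \ref{wall}(2).
\end{proof}

\section{$p$-adic integration}

For a finite extension $K/F$ we use the normalized absolute value of $K$ and the Haar measure giving $\FO_K$ volume one. Proper subvarieties of an irreducible variety have measure zero, so we pass freely to dense open subsets.

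\subsection{The measure on the moduli spaces}
Let $E$ be an object of $\Spl(\bar F)$ with field of moduli $K$. Choose isomorphisms $\gamma^*E\cong E$ for $\gamma\in\Gal(\bar F/K)$. Their failure to be a descent datum is a scalar $2$-cocycle, which represents $\alpha(E)\in\Br(K)$. Put $\varphi(E)=\exp(2\pi i\inv_K\alpha(E))$.

Let $v\in N^\Gamma$ be admissible and let $\sigma\in\FD$. By Proposition \ref{wall}(1), $X_\sigma(v)$ is defined over $F$. On a dense open subset, the sum of the Mukai forms of the non-rigid summands is a symplectic form $\eta_\sigma$. For a general $F$-point $x$ put
\[\psi(x)=\prod_E\varphi(E)^{n(E)},\]
where $E$ runs through representatives of the $\Gamma$-orbits of non-rigid summands of $x$. Define
\[\pBPS_\sigma(v)=\int_{X_\sigma(v)(F)}\psi\,|\eta_\sigma^n/n!| .\]

\begin{proposition}\label{constant}
\begin{enumerate}
\item $\pBPS_\sigma(v)$ is independent of $\sigma\in\FD$.
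\item Let $\sigma'$ be generic and close to $\sigma\in\FD$. Let $U\subset\Spl$ be a non-empty open $F$-subspace with $U_{\bar F}\subset M_{\sigma'}(v)$. Then $\pBPS_\sigma(v)=\int_{U(F)}\varphi^n\,d\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y$ be either $U$, or $X_\tau(v)$ for some $\tau\in\FD$ close to $\sigma$. By Proposition \ref{wall}, semisimplification is a birational map $\gr\colon Y\to X_\sigma(v)$. It is defined over $F$, and it matches the symplectic forms by additivity. We show that it also matches the integrands. This gives (2), and it gives (1) because $\FD$ is connected.

Let $y\in Y(F)$ be general and let $E$ be a non-rigid summand of $y$. By Lemma \ref{additive},
\begin{equation}\label{eq:ineq}
n(E)\le\textstyle\sum n(E'),
\end{equation}
where $E'$ runs through the non-rigid $\sigma$-stable factors of $E$. Sum this over all $E$. The left side gives $n$. The right side gives at most $n$, since each $E'$ occurs only once in $\gr(y)$. So \eqref{eq:ineq} is an equality, and each non-rigid summand $E'$ of $\gr(y)$ belongs to exactly one such $E$.

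The field of moduli $K'$ of $E'$ therefore contains the field of moduli $K$ of $E$. Having multiplicity one, $E'$ is an isotypic component of a layer of the socle filtration of $E$. Hence the isomorphisms $\gamma^*E\cong E$, for $\gamma\in\Gal(\bar F/K')$, induce isomorphisms $\gamma^*E'\cong E'$ with the same cocycle. Thus $\alpha(E')$ is the restriction of $\alpha(E)$, and
\[\varphi(E')=\varphi(E)^{[K':K]} .\]
The $\Gal(\bar F/K)$-orbit of $E'$ has $[K':K]$ elements. By the equality in \eqref{eq:ineq}, the product of $\varphi(E')^{n(E')}$ over these orbits is $\varphi(E)^{n(E)}$. Multiplying over the orbits of $E$ finishes the proof.
\end{proof}

From now on $\pBPS(v)$ denotes this common value, for any admissible $v\in N^\Gamma$. By (2) it agrees with \eqref{eq:def} whenever $M_H(v)\neq\emptyset$. Shifting gives $\pBPS(-v)=\pBPS(v)$. We write $\pBPS_K(v)$ for the invariant of $S_K$.

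\subsection{Symmetric products}
For $e\in N^\Gamma$ primitive and isotropic, define $z_n(e)$ by
\begin{equation}\label{eq:zn}
\sum_{n\ge0}z_n(e)\,t^n=\exp\Bigl(\sum_{K/F}\frac{|\disc(K/F)|_F}{|\Aut(K/F)|}\ \pBPS_K(e)\ t^{[K:F]}\Bigr).
\end{equation}
The sum is over isomorphism classes of finite field extensions.

Let $T^\circ=M_\sigma(e)$ be non-empty, with $\sigma\in\FD$, and let $\eta_T$ be its Mukai form. On the locus of reduced cycles in $\Sym^nT^\circ$ let $\mu_n=|(\sum\mathrm{pr}_j^*\eta_T)^n/n!|$. For such a cycle $W$ defined over $F$, let $\varphi(W)$ be the product of the $\varphi(x)$ over its closed points.

\begin{lemma}\label{sym}
We have $z_n(e)=\int_{(\Sym^nT^\circ)(F)}\varphi(W)\,d\mu_n$.
\end{lemma}
\begin{proof}
Let $A$ be an \'etale $F$-algebra of degree $n$. The cycles isomorphic to $\operatorname{Spec}A$ form the quotient of a subset of full measure in $T^\circ(A)$ by a free action of $\Aut(A/F)$. Express each of the two coordinates of $T^\circ$ in an integral basis of $A$. The passage to its $n$ conjugates has determinant a square root of $\disc(A/F)$. So $\mu_n$ pulls back to $|\disc(A/F)|_F$ times the product of the measures $|\eta_T|$ over the factors of $A$. The integrand is also a product over these factors. Summing over $A$ gives \eqref{eq:zn} by the exponential formula.
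\end{proof}

\subsection{A mass formula}
Let $e_0=(0,0,1)$ be the class of a point. Then $\pBPS_K(e_0)=\int_{S(K)}|\eta|$.

\begin{proposition}\label{mass}
For all $n$ we have $z_n(e_0)=z_n(S)$.
\end{proposition}

\begin{proof}
Let $b_d(F)\,t^d$ be the contribution of the totally ramified extensions of degree $d$ to the inner sum of \eqref{eq:zn}, for $e=e_0$. We claim that
\begin{equation}\label{eq:bd}
b_d(F)=\sum_I\#D_I^\circ(k)\,(q-1)^{|I|-1}\sum_{\nu\in\BZ^I_{>0},\ m\cdot\nu=d}q^{-1-a\cdot\nu}.
\end{equation}
Let $F_f/F$ be unramified of degree $f$. It has $f$ embeddings in any extension of residue degree $f$, so the whole inner sum is $\sum_{d,f}b_d(F_f)\,t^{df}/f$. The model stays regular with simple normal crossings over $F_f$. So \eqref{eq:bd}, applied to all $F_f$, identifies this sum with the logarithm of \eqref{eq:product}.

To prove \eqref{eq:bd}, fix $y\in D_I^\circ(k)$. For suitable regular parameters, the completed local ring of $\mathcal X$ at $y$ is $\FO[[x_1,x_2,x_3]]/(G)$, where
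\[G=u\prod_{i\in I}x_i^{m_i}-\varpi,\qquad \eta=u'\prod_{i\in I}x_i^{a_i-1}\ \frac{dx_1dx_2dx_3}{dG},\]
and $u,u'$ are units. Let $K/F$ be totally ramified of degree $d$. The points of $S(K)$ specializing to $y$ are the zeros of $G$ in $(\mathfrak m_K)^{\oplus3}$. Their orders $\nu_i=\ord_K x_i$, for $i\in I$, satisfy $m\cdot\nu=d$.

Fix such a $\nu$, and let $V_K$ be the volume of the corresponding set of zeros for $dx_1dx_2dx_3/dG$. Since $S$ is smooth, for all large $r$
\[V_K=q^r\operatorname{vol}\{x\in(\mathfrak m_K)^{\oplus3}:\ \ord_Kx_i=\nu_i\ (i\in I),\ \ord_KG(x)\geq r\}.\]
There are finitely many $K$ of degree $d$, so one $r>d$ works for all of them.

Put $R=\FO[[s]]$. Let $P=s^d+\varpi\,c(s)$ be a uniformly distributed Eisenstein polynomial, so that $\deg c<d$ and $c(0)$ is a unit. Let $\FO_K=R/(P)$. By Serre's formula \cite{Se}, summing over $K$ with the weights $|\disc(K/F)|_F/|\Aut(K/F)|$ amounts to averaging over $P$ and multiplying by $q^{1-d}$.

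A uniformly distributed point of $(\mathfrak m_K)^{\oplus3}$ is the image of a uniformly distributed $x(s)\in(sR)^{\oplus3}$, chosen independently of $P$. Put $G_x=G(x(s))$. The average of $V_K$ is then $q^{r-3}$ times the probability that
\begin{equation}\label{eq:event}
G_x\in(P,s^r)\quad\text{and}\quad\ord_Kx_i=\nu_i\ \ (i\in I).
\end{equation}
We compute this probability by fixing $x$ first.

Since $G_x(0)=-\varpi$, the ring $R/(G_x)$ is a discrete valuation ring with uniformizer $s$. The ideals $(P,s^r)$ and $(G_x,s^r)$ both have colength $r$. So $G_x\in(P,s^r)$ if and only if they are equal, if and only if $P\in(G_x,s^r)$. Let $\bar\nu_i$ be the order of $x_i(s)$ modulo $\varpi$. If the ideals are equal, reduction modulo $\varpi$ gives $m\cdot\bar\nu=d$. Then $\bar\nu_i<\ord_K(\varpi s)$ for $i\in I$, and so $\ord_Kx_i=\bar\nu_i$. Hence \eqref{eq:event} is the event that $\bar\nu=\nu$ and $P\in(G_x,s^r)$.

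The condition $\bar\nu=\nu$ has probability $\prod_{i\in I}(q-1)q^{-\nu_i}$. If it holds, $R/(G_x)$ has the $\FO$-basis $1,s,\dots,s^{d-1}$, so $c(s)$ is uniformly distributed among its units. The second condition says that $c(s)\equiv-s^d/\varpi$ modulo $s^{r-d}$. This has probability $(q-1)^{-1}q^{d+1-r}$.

The factor $\prod x_i^{a_i-1}$ of $\eta$ has absolute value $\prod q^{-(a_i-1)\nu_i}$. So the pair $(y,\nu)$ contributes
\[q^{1-d}\cdot q^{r-3}\cdot\frac{q^{d+1-r}}{q-1}\cdot\prod_{i\in I}(q-1)q^{-a_i\nu_i}=(q-1)^{|I|-1}q^{-1-a\cdot\nu}.\]
This proves \eqref{eq:bd}.
\end{proof}

\section{Gerbes and Lichtenbaum duality}

We keep the notation of Section \ref{sec:iso}, with $e\in N^\Gamma$ and $T^\circ\neq\emptyset$.

\subsection{Twisted line bundles on a curve}
Let $Y\subset T^\circ$ be smooth, proper and geometrically connected. Let $L$ be a twisted line bundle on $Y_{\bar F}$ whose isomorphism class is $\Gamma$-invariant, and write $\varphi(L)=\varphi(\Psi(L))$. Isomorphisms $\gamma^*L\cong L$ restrict to the fibres of $L$. Moreover $\Psi$ takes the fibre at $x$ to the object parametrized by $x$. So $\alpha(x)$ is the restriction of $\alpha(\Psi(L))$ for each closed point $x\in Y$. For every reduced cycle $W$ on $Y$ this gives
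\begin{equation}\label{eq:fibre}
\varphi(W)=\varphi(L)^{\deg W}.
\end{equation}

Now let $Y=C$ be a curve of genus $g\ge1$, with Jacobian $J$. Let $d_0$ be the least positive integer with $\Pic^{d_0}_C(F)\neq\emptyset$. We use three results of Lichtenbaum \cite{Li}; for the first two see also \cite[Proposition 4.3.2 and \S5]{COW}.
\begin{itemize}
\item[(L1)] $d_0$ divides $g-1$.
\item[(L2)] The obstruction homomorphism $J(F)\to\Br(F)$ has image of order $d_0$.
\item[(L3)] Evaluation of a class in $\Br(C)$ on divisors defines a character of $\Pic(C)$. This character is trivial on divisor classes of degree zero only if the class comes from $\Br(F)$.
\end{itemize}

A general point of $\Pic^g_C(F)$ has a unique effective representative $W$, which is reduced and defined over $F$. So $\varphi(W)$ is defined almost everywhere on $\Pic^g_C(F)$. A non-zero $g$-form $\omega$ on $J$ induces one on every $J$-torsor.

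\begin{lemma}\label{curve}
Let $P$ be a geometrically connected component, defined over $F$, of the scheme of twisted line bundles on $C$. Then
\[\int_{P(F)}\varphi(L)^g\,|\omega|=\int_{\Pic^g_C(F)}\varphi(W)\,|\omega| .\]
\end{lemma}

\begin{proof}
Translation by $A\in J(F)$ multiplies $\varphi(L)$ by the exponentiated Hasse invariant of the obstruction class of $A$.

Suppose $d_0>1$. By (L1), $d_0$ is prime to $g$. So $\Pic^g_C(F)$ is empty and the right side vanishes. On the left, either $P(F)$ is empty, or by (L2) the integrand is a translate of a non-trivial character of $J(F)$. So the left side vanishes too.

Suppose $d_0=1$ and $P(F)$ contains a point $L$. By (L2) and \eqref{eq:fibre}, both integrands are the constant $\varphi(L)^g$. Both domains are translates of $J(F)$.

Suppose finally that $d_0=1$ and $P(F)$ is empty. Then $\alpha|_C$ does not come from $\Br(F)$, since otherwise $P$ would be isomorphic to some $\Pic^d_C$. By (L2) every point of $J(F)$ is a divisor class. By (L3), $\varphi(W)$ is then a translate of a non-trivial character of $J(F)$, and both sides vanish.
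\end{proof}

\subsection{Integration over a linear system}
Let $B$ be the $F$-variety of smooth connected proper curves in $T^\circ$ which belong to a given $\Gamma$-invariant class in $e^\perp/e$. Suppose that it is non-empty and that the curves have genus $g\geq1$. Then $B_{\bar F}$ is open in a complete linear system of dimension $g$ on $T$. Let $\mathcal C\to B$ be the universal curve. Let $\mathcal P\to B$ parametrize the twisted line bundles $L$ for which $\Psi(L)$ has a given class $v\in N^\Gamma$. Through $\Psi$ it is an open $F$-subspace of $\Spl$.

The linear system cuts out the complete canonical system on each curve $C$ in $B$. So $g$ general points of $C$ lie on no other member. Together with the Abel--Jacobi map, this gives birational maps over $F$
\[\Sym^gT^\circ\longleftarrow\Sym^g(\mathcal C/B)\longrightarrow\Pic^g(\mathcal C/B).\]

\begin{proposition}\label{fubini}
The measures $\varphi^g\mu$ on $\mathcal P(F)$ and $\varphi(W)\mu_g$ on $(\Sym^gT^\circ)(F)$ have the same push-forward to $B(F)$.
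\end{proposition}

\begin{proof}
After a dominant \'etale base change $B'\to B$, choose a twisted line bundle $L_0$ on the universal curve such that tensoring with $L_0$ identifies $\Pic^g$ with $\mathcal P$. On the $g$-th fibre power of the curve, the family $L_0(x_1+\dots+x_g)$ is an iterated extension of $L_0$ and twisted skyscraper sheaves at the $x_j$. By additivity, the Mukai form of $\mathcal P$ pulls back to
\[\vartheta+\textstyle\sum_j\mathrm{pr}_j^*\eta_T,\]
where $\vartheta$ comes from $B'$.

Let $\mathcal I$ be the ideal of differential forms generated by the $1$-forms of $B'$. Each $\mathrm{pr}_j^*\eta_T$ lies in $\mathcal I$, because a $2$-form vanishes on a curve. Also $\vartheta\in\mathcal I^2$ and $\mathcal I^{g+1}=0$. Hence $\vartheta$ does not contribute to the $g$-th power.

So translation by $L_0$ matches the top forms which define $\mu_g$ and $\mu$. Divide both by a top form on $B$. For general $b\in B(F)$ the quotients are regular $g$-forms on $\Pic^g_{\mathcal C_b}$ and $\mathcal P_b$. They are induced by one and the same form on the Jacobian, as can be checked over $\bar F$. Lemma \ref{curve} and Fubini's theorem now give the result.
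\end{proof}

\section{Main theorem}
\setcounter{equation}{0}

The previous sections combine into one statement, valid for every K3 surface over $F$.

\begin{proposition}\label{key}
Let $v\in N^\Gamma$ be admissible, with $v^2=2n-2$. Let $e\in N^\Gamma$ be primitive and isotropic, with $|(v,e)|\le1$. Then $\pBPS(v)=z_n(e)$.
\end{proposition}

\begin{proof}
\emph{Case 1: $(v,e)=\pm1$.} By Propositions \ref{cusp}(a) and \ref{constant}(2), we may integrate over the objects $\Psi(L\otimes I_W)$. The bundle $L$ is determined by $v$, so its isomorphism class is $\Gamma$-invariant. For $W$ defined over $F$, the obstruction class of $L\otimes I_W$ is that of $L$. By \eqref{eq:fibre} the integrand is $\varphi(L)^n=\varphi(W)$. By additivity the measure is $\mu_n$. Lemma \ref{sym} applies.

\emph{Case 2: the hypothesis of Proposition \ref{cusp}(b) holds.} By that proposition and Proposition \ref{constant}(2), $\pBPS(v)$ is the total mass of $\varphi^n\mu$ on $\mathcal P(F)$. Proposition \ref{fubini} and Lemma \ref{sym} apply.

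\emph{Case 3: $(v,e)=0$ and $v^2=0$.} We must show that $\pBPS(v)=\pBPS(e)$, and may assume $v\ne\pm e$. Let $\Pi\subset N^\Gamma$ be the primitive isotropic lattice of rank two containing $v$ and $e$. By Case 2, the two vectors of any basis of $\Pi$ have the same invariant. By Euclid's algorithm, any two primitive vectors of $\Pi$ are joined by a chain in which consecutive vectors form a basis. This settles the case. The same argument works over every finite extension of $F$. By \eqref{eq:zn} it therefore shows that
\begin{equation}\label{eq:plane}
z_j(e)=z_j(e')\quad\text{for all }j
\end{equation}
whenever $e,e'\in N^\Gamma$ are primitive, isotropic and orthogonal.

\emph{Case 4: $(v,e)=0$, $v^2>0$, and some isotropic $\bar w\in e^\perp/e$ has $\bar w\cdot\beta=1$.} Here $\beta$ is the image of $v$. Let $w\in e^\perp$ be a lift of $\bar w$. We claim that $w$ is $\Gamma$-invariant. The stabilizer of $\bar w$ acts on $w+\BZ e$ by translations, through a finite group. So it fixes $w$.

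Suppose that $\gamma\bar w\ne\bar w$ for some $\gamma\in\Gamma$. Both classes are primitive and lie on the boundary of the same half of the positive cone, so $\bar w\cdot\gamma\bar w\geq1$. The Hodge index theorem gives
\[4\le\beta^2\,(\bar w+\gamma\bar w)^2\le\bigl(\beta\cdot(\bar w+\gamma\bar w)\bigr)^2=4 .\]
Hence $\bar w\cdot\gamma\bar w=1$ and $\gamma\bar w=\beta-\bar w$. The orbit of $w$ therefore has exactly two elements, and $w-\gamma w$ is a root orthogonal to $N^\Gamma$. This contradicts Lemma \ref{reach}, and proves the claim.

Now $w$ is isotropic, $(v,w)=1$ and $(w,e)=0$. By Case 1 and \eqref{eq:plane} we get $\pBPS(v)=z_n(w)=z_n(e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The class $v$ is admissible, because stability is an open condition in $\Stab$. Part (1) follows from Proposition \ref{constant} and the finiteness of volumes noted in Section 2.1. For (2) we may take $e$ primitive, and then $\pBPS(v)=z_n(e)$ by Proposition \ref{key}.

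For (3), recall that $z_n(e_0)=z_n(S)$ by Proposition \ref{mass}. If $v$ has rank at most one, apply Proposition \ref{key} with $e=e_0$. If $S$ is elliptic, take a non-zero $f\in\Pic(S)$ with $f^2=0$. The plane spanned by $e_0$ and $(0,f,0)$ is isotropic and fixed by $\Gamma$. It contains a primitive vector $e$ orthogonal to $v$. Proposition \ref{key} and \eqref{eq:plane} give
\[\pBPS(v)=z_n(e)=z_n(e_0)=z_n(S).\]

For (4), line bundles on smooth members of $|\beta|$ are stable for every $H$. They are dense in $M_H(v)$ by Proposition \ref{wall}(2). Apply Proposition \ref{fubini} with $e=e_0$ and $T^\circ=S$, where $\varphi(W)=1$. It identifies the push-forward of $\varphi^n\mu$ with that of $\mu_n$, which does not involve $\chi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $e=e_0$ every term of the inner sum in \eqref{eq:zn} is non-negative, and the term of $K$ is positive exactly when $S(K)\ne\emptyset$. So $z_n(S)>0$ exactly when $S$ has an effective zero-cycle of degree $n$. In that case the integral \eqref{eq:def} is non-zero, so its domain is non-empty. If there is a universal sheaf, then $\varphi=1$. As $M_H(v)$ is smooth, the integral is then positive as soon as there is an $F$-point.
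\end{proof}

\end{document}
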